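\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathpazo}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{question*}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calF}{\mathcal F}
\newcommand{\calP}{\mathcal P}
\newcommand{\calW}{\mathcal W}
\newcommand{\dd}{\mathrm d}

\title{Hyperbolic-by-cyclic groups with abelian cusps are cubulable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We cubulate every hyperbolic-by-cyclic group that is hyperbolic relative to virtually abelian subgroups. For free-by-cyclic groups, this settles a conjecture of Hagen and Wise. The main tool is a converse to the malnormal special quotient theorem: a relatively hyperbolic group is relatively cubulable as soon as one sufficiently long Dehn filling is hyperbolic and cubulable. The same tool (i) relatively cubulates the mapping torus of any automorphism of a torsion-free residually finite hyperbolic group, and (ii) extends the cubulation of hyperbolic ascending HNN extensions from free groups to all hyperbolic groups.
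\end{abstract}

\section{Introduction}

Our first goal is this statement:

\begin{thm*}[Corollary~\ref{cor:main}]
Let $G$ be a hyperbolic group. If $G\rtimes\Z$ is hyperbolic relative to virtually abelian subgroups, then it is cubulable.
\end{thm*}

Here \emph{cubulable} means acting properly and cocompactly on a CAT(0) cube complex. Torsion is allowed. With no peripheral subgroups, this is the theorem of Dahmani, Krishna and Mutanguha \cite{DKM}, which extends Hagen and Wise's work on free groups \cite{HW15,HW16} and which we use as a black box. Other known cases include punctured surface bundles with pseudo-Anosov monodromy \cite{Wise} and $G=F_2$ \cite{BK}. For $G$ free, Hagen and Wise conjectured that the groups in the theorem act freely on locally finite, finite-dimensional CAT(0) cube complexes \cite[Introduction]{HW16}. We obtain this with a compact quotient.

Some restriction on the peripheral subgroups is needed, as Gersten's free-by-cyclic group is not CAT(0) \cite{Gersten}. Following Einstein and Groves \cite{EG}, call a relatively hyperbolic pair $(\Gamma,\calP)$ \emph{relatively cubulable} if $\Gamma$ acts cocompactly on a CAT(0) cube complex so that each $P\in\calP$ is elliptic and each infinite cell stabiliser has finite index in a conjugate of some $P\in\calP$.

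\begin{thm*}[Theorem~\ref{thm:relative} and Corollary~\ref{cor:poly}]
Let $G$ be hyperbolic relative to residually finite subgroups, whose conjugacy classes are permuted by an automorphism $\phi$. If $G\rtimes_\phi\Z$ is hyperbolic relative to their suspensions, then it is relatively cubulable.

In particular, the mapping torus of any automorphism of a torsion-free residually finite hyperbolic group is cubulable relative to the suspensions of the maximal polynomially growing subgroups.
\end{thm*}

Dahmani and Krishna treated fully irreducible atoroidal automorphisms of non-sporadic free products, without assuming residual finiteness. They asked about arbitrary automorphisms of torsion-free hyperbolic groups \cite[Sec.~1.3]{DKcube}. The theorem answers their question for residually finite groups, and so for every automorphism of a free group of finite rank.

Surjectivity of the monodromy can also be given up.

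\begin{thm*}[Theorem~\ref{thm:ascending}]
Every hyperbolic ascending HNN extension of a hyperbolic group is cubulable.
\end{thm*}

For free groups, the irreducible case is in \cite{HW16} and the general case is in a recent preprint of OpenAI \cite{OAI}. We reduce to that case, so this theorem depends on the preprint. The other theorems do not.

All three statements come from one fact about Dehn fillings.

\begin{thm*}[Theorem~\ref{thm:lift} and Corollary~\ref{cor:converse}]
For each relatively hyperbolic pair $(\Gamma,\calP)$ there is a finite set $B\subset\Gamma\setminus\{1\}$ with the following property. If a single Dehn filling whose kernels avoid $B$ is hyperbolic and cubulable, then $(\Gamma,\calP)$ is relatively cubulable. If moreover $\Gamma$ is hyperbolic and each $P\in\calP$ is cubulable, then $\Gamma$ is cubulable.
\end{thm*}

The closest earlier result is the filling criterion of \cite{OAI}, where the strategy of recovering specialness from fillings already appears. That criterion concerns hyperbolic groups that are coherent, locally indicable, of cohomological dimension at most two, and acyclic over a suitable division ring, and it proceeds by virtual fibring. We need none of these hypotheses, because we lift walls directly. The convex hull of a wall in the filling, together with the horoballs it enters deeply, is quasiconvex with a constant independent of the wall. This can be checked at a scale where the filling is invisible, so it passes to the components of the preimage. Adding horoballs is reminiscent of the saturations in \cite{DKcube}.

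The usual consequences follow.

\begin{cor*}
If $\Gamma$ is as in the first or the third theorem, then:
\begin{enumerate}
\item $\Gamma$ is a CAT(0) group;
\item $\Gamma$ is virtually compact special \cite{Agol,Reyes}; and
\item $\Gamma$ is linear over $\Z$ \cite{HaglundWise}.
\end{enumerate}
\end{cor*}

Our method needs finite quotients of the peripheral subgroups, so part of Dahmani and Krishna's question remains open.

\begin{question*}
Does the second theorem hold without residual finiteness?
\end{question*}

\section{Cuts}\label{sec:cuts}

Graphs are connected, simplicial and locally finite, and we identify them with their vertex sets. A subset is \emph{connected} if it spans a connected subgraph. We write $\dd U$ for the set of edges with exactly one endpoint in $U$, and $(x\cdot y)_o$ for the Gromov product. A set is \emph{$H$-finite} if it is a finite union of $H$-orbits.

A set of edges has the form $\dd U$ exactly when every loop crosses it an even number of times, and it then determines $U$ up to complement.

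\begin{lem}\label{lem:restrict}
Fix a family of \emph{small} loops that generates the mod $2$ homology of a graph, and let $V,Z$ be sets of vertices. Let $c$ be the set of edges of $\dd V$ contained in $Z$. If every small loop through an edge of $c$ lies in $Z$, then $c=\dd U$ for some $U$.
\end{lem}
\begin{proof}
A small loop either misses $c$ or crosses it as often as it crosses $\dd V$.
\end{proof}

We shall twice use the \emph{local-to-global principle} \cite[Ch.~3]{CDP}. Given $\delta$ and $a$, there are $\ell$ and $\mu$ such that the following holds in every $\delta$-hyperbolic graph. Suppose that each subpath of length at most $\ell$ of a path is at most $a$ longer than the distance between its endpoints. Then the path is within Hausdorff distance $\mu$ of any geodesic with the same endpoints.

For the rest of this section, $Q$ is a cubulable hyperbolic group. Thus $Q$ is residually finite and virtually torsion-free, and its quasiconvex subgroups are separable \cite{Agol,HaglundWise}. Let $Q$ act properly and cocompactly on a graph $Y$. A \emph{cut} is a subset $U\subset Y$ preserved by a quasiconvex subgroup $H\le Q$ for which $\dd U$ is $H$-finite.

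\begin{prop}\label{prop:cuts}
Let $A,A'\subset Y$ be disjoint, with $(a\cdot a')_o$ bounded over $a\in A$ and $a'\in A'$. Then some cut contains $A$ and misses $A'$.
\end{prop}

We first work in the $1$-skeleton $C$ of a CAT(0) cube complex on which $Q$ acts properly and cocompactly. For nonempty closed sets $E,E'\subset\partial C$, say that a cut \emph{separates $E$ from $E'$} if it contains all vertices in some neighbourhood of $E$ and none in some neighbourhood of $E'$. The next lemma is in the spirit of the combination theorems of Gitik \cite{Gitik} and of Baker and Cooper \cite{BC}.

\begin{lem}\label{lem:join}
If cuts $U_1,U_2\subset C$ separate $E$ from $E_1,E_2$ respectively, then some cut separates $E$ from $E_1\cup E_2$.
\end{lem}
\begin{proof}
Let $H_i$ be a quasiconvex subgroup as in the definition for $U_i$, and fix a vertex $o$. By the convex core theorem \cite{Haglund,SW}, there is a convex $H_i$-finite set $Z_i$ containing $o$ and the vertices of every cube that has an edge in $\dd U_i$. Both $U_i\cup Z_i$ and $(C\setminus U_i)\cup Z_i$ are convex, since a geodesic could leave and re-enter them only through $Z_i$. Put
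\[W^0=\bigl(Z_1\cap(U_2\cup Z_2)\bigr)\cup\bigl((U_1\cup Z_1)\cap Z_2\bigr).\]
This set lies in a bounded neighbourhood of each of $U_1$, $U_2$ and $C\setminus(U_1\cap U_2)$, so its limit set misses $E\cup E_1\cup E_2$. Let $\Omega$ be the set of vertices in a small closed neighbourhood of $E\cup E_1\cup E_2$. There is an integer $b$ with $(y\cdot z)_o\le b$ for all $y\in\Omega$ and $z\in W^0$. It suffices to find a cut that agrees with $U_1\cap U_2$ on $\Omega$.

Take integers $\ell,\mu$ from the local-to-global principle with $a=2$, and let $R>\ell+b+2\mu+1$. The elements $g$ with $d(Z_i,gZ_i)\le2R$ form finitely many double cosets of $H_i$. By separability, there is a finite index normal subgroup $N$ of $Q$ such that $d(Z_i,gZ_i)>2R$ for all $g\in N\setminus H_i$ and $i=1,2$. Distinct $N$-translates of $\dd U_i$ are disjoint, so their union is $\dd V_i$ for some set $V_i$. Choose $V_i$ to agree with $U_i$ at $o$. Set $V=V_1\cap V_2$ and
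\[W=\bigl(NZ_1\cap(V_2\cup NZ_2)\bigr)\cup\bigl((V_1\cup NZ_1)\cap NZ_2\bigr),\]
and let $Z$ be the component of $W$ containing $o$. On the $R$-ball about $o$ we have $V_i=U_i$ and $Z=W=W^0$; note that $W^0$ is a union of two convex sets through $o$.

We claim that $Z$ is $\mu$-quasiconvex. An $R$-ball meets at most one $N$-translate of each $Z_i$. So on any $R$-ball, $W$ agrees with a union $K_1\cup K_2$ of two convex sets. Consider a path in $Z$ of length at most $\ell$ from $x$ to $y$, and use the ball about $x$. If $x$ and $y$ lie in the same $K_i$, then a geodesic joins them in $Z$. Otherwise, say $x\in K_1$ and $y\in K_2$, the path contains equal or adjacent vertices $u_1\in K_1$ and $u_2\in K_2$. The median $m_i$ of $x,y,u_i$ lies in $K_i$ and on a geodesic from $x$ to $y$, and $d(m_1,m_2)\le1$. The broken geodesic $x,m_1,m_2,y$ therefore lies in $Z$ and has length at most $d(x,y)+2$. The local-to-global principle now applies to shortest paths in $Z$, proving the claim.

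A cube with an edge in $\dd V$ has all its vertices in $W$. Indeed, say the edge is in $\dd V_1$. Then the cube lies in $NZ_1$ and meets $V_2$, so it lies in $V_2$ or in $NZ_2$. In the same way, the edges of $\dd(U_1\cap U_2)$ lie in $W^0$. Lemma~\ref{lem:restrict}, with squares as small loops, gives a set $U$ such that $\dd U$ consists of the edges of $\dd V$ in $Z$. Choose $U$ to agree with $V$ at $o$. A finite index subgroup of $N$ preserves $V_1$ and $V_2$, and the stabiliser of $Z$ in that subgroup has finitely many orbits in $Z$. This stabiliser is thus quasiconvex, and a subgroup of index at most two preserves $U$. So $U$ is a cut.

Finally, let $y\in\Omega$. A geodesic $[o,y]$ meets $W^0$ only within distance $b$ of $o$. Suppose it met $Z$ at distance at least $b+\mu+1$. Its vertex at distance $b+\mu+1$ would then be $\mu$-close to some $z\in Z$. Such a $z$ lies in $W^0$ and has $(y\cdot z)_o>b$, which is impossible. Hence $[o,y]$ meets $\dd U$ and $\dd(U_1\cap U_2)$ in the same edges, and $y\in U$ if and only if $y\in U_1\cap U_2$.
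\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cuts}]
A point of $\partial C$ lies in the limit sets of only finitely many hyperplanes, because a ray towards it eventually stays uniformly close to each of them. So a bi-infinite geodesic crosses some hyperplane whose limit set contains neither endpoint. A halfspace of that hyperplane is a cut separating the endpoints. By compactness and Lemma~\ref{lem:join}, each point of $\partial C$ is separated from each closed set that misses it. The same argument, applied to complements, separates any two disjoint closed sets.

Let $E,E'$ be the limit sets of $A,A'$; they are disjoint. If $E$ is empty take $U=\emptyset$, and otherwise if $E'$ is empty take $U=Y$, with $H$ trivial in both cases. If neither is empty, choose a quasi-isometry $Y\to C$ that is equivariant under a torsion-free finite index subgroup of $Q$. Pulling back a cut that separates $E$ from $E'$ gives a cut $U\subset Y$ whose group $H$ has limit set disjoint from $E\cup E'$.

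In every case $M=(A\setminus U)\cup(A'\cap U)$ is finite, and $hM$ meets $A\cup A'$ for only finitely many $h\in H$. Choose a finite index subgroup $H'\le H$ containing no such $h\ne1$. The symmetric difference of $U$ and $H'M$ is the required cut.
\end{proof}

\section{Ingredients}\label{sec:ingredients}

Relatively hyperbolic groups are finitely generated, and their peripheral structures are finite families of infinite subgroups. We refer to \cite{Bowditch,Osin06,Hruska} for standard facts. In particular, a hyperbolic group is hyperbolic relative to a finite family exactly when that family is almost malnormal and quasiconvex.

Let $(\Gamma,\calP)$ be relatively hyperbolic. Let $X_0$ be a Cayley graph of $\Gamma$ for a finite generating set that contains generators of each $P\in\calP$. The \emph{cusped space} $X$ of \cite{GM08} is obtained by attaching to each coset $gP$ a \emph{horoball} with vertex set $gP\times\{0,1,2,\dots\}$. The second coordinate is the \emph{depth}. Vertical edges join $(x,n)$ to $(x,n+1)$, and horizontal edges join $(x,n)$ to $(y,n)$ when $0<d_P(x,y)\le2^n$. The graph $X$ is hyperbolic. Write $X_n$ for the $\Gamma$-finite set of vertices of depth at most $n$. An \emph{$n$-horoball} is the part of a horoball at depth at least $n$.

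Let $J(S)$ be the union of all geodesics with endpoints in $S\subset X$. A subgroup $H$ is \emph{relatively quasiconvex} if $J(H)\cap X_0$ is $H$-finite. In that case $J(S)\cap X_n$ is $H$-finite for every $H$-finite $S$ and every $n$. Undistorted subgroups are relatively quasiconvex. A relatively quasiconvex subgroup is finitely generated if its intersections with the conjugates of the peripheral subgroups are. For all this, see \cite[Secs.~6--7, Thms.~1.5 and~9.1]{Hruska}.

A \emph{filling} is a quotient $\pi\colon\Gamma\to\bar\Gamma=\Gamma/K$, where $K$ is normally generated by \emph{kernels} $N_P\trianglelefteq P$, one for each $P\in\calP$. A property holds for \emph{sufficiently long} fillings if it holds whenever the kernels avoid a certain finite subset of $\Gamma\setminus\{1\}$.

\begin{thm}[cf.\ {\cite[Thm.~1.1]{Osin07}}, \cite{GM08}, {\cite[Prop.~2.3]{AGM09}}]\label{thm:filling}
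There is $\delta$ such that, for each finite $B_0\subset\Gamma\setminus\{1\}$, all sufficiently long fillings satisfy the following. The groups $\bar P=P/N_P$ embed in $\bar\Gamma$, which is hyperbolic relative to them; the corresponding cusped space $\bar X$ is $\delta$-hyperbolic; and $K\cap B_0=\emptyset$. In particular, $\bar\Gamma$ is hyperbolic if every $\bar P$ is. \qed
\end{thm}

Here $\bar X$ is built from the image generating set, with horoballs also on the finite $\bar P$. Up to loops and multiple edges it is $K\backslash X$. So the projection $\pi\colon X\to\bar X$ is $1$-Lipschitz and preserves depth, and paths lift.

Next come Wise's malnormal special quotient theorem and two results of Groves and Manning. We have replaced ``virtually special'' by ``cubulable''. For hyperbolic groups these notions agree and are commensurability invariants, by \cite{Agol} and \cite[Lem.~7.14]{Wise}.

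\begin{thm}[cf.\ {\cite[Thm.~12.2]{Wise}}, {\cite[Cor.~2.8]{AGM16}}]\label{thm:msqt}
If $\Gamma$ is hyperbolic and cubulable, then there are finite index subgroups $\dot P\trianglelefteq P$ such that every filling with each $N_P$ of finite index in $\dot P$ is hyperbolic and cubulable. \qed
\end{thm}

\begin{thm}[cf.\ {\cite[Thm.~D]{GM23}}]\label{thm:gm}
A hyperbolic group is cubulable if it has a cocompact action on a CAT(0) cube complex with quasiconvex cubulable cell stabilisers. \qed
\end{thm}

\begin{thm}[cf.\ {\cite[Cor.~6.6]{GM23}}, \cite{EG}]\label{thm:descend}
Let $C$ be a relative cubulation of $(\Gamma,\calP)$. There are finite index subgroups $\dot P\le P$ such that $K\backslash C$ is a CAT(0) cube complex for all sufficiently long fillings with $N_P\le\dot P$. \qed
\end{thm}

If every $\bar P$ in such a filling is virtually cyclic, then so are the cell stabilisers of $K\backslash C$. Hence $\bar\Gamma$ is hyperbolic and cubulable, by Theorems~\ref{thm:filling} and~\ref{thm:gm}.

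Our fillings of mapping tori will be cubulated by the next two theorems. The second is used only in Section~\ref{sec:ascending}.

\begin{thm}[cf.\ {\cite[Cor.~5.4]{DKM}}]\label{thm:dkm}
A hyperbolic group of the form $G\rtimes\Z$, with $G$ hyperbolic and possibly with torsion, is cubulable. \qed
\end{thm}

\begin{thm}[cf.\ {\cite[Thm.~1.2]{OAI}}]\label{thm:oai}
A hyperbolic ascending HNN extension of a finitely generated free group is cubulable. \qed
\end{thm}

\section{The lift}\label{sec:lift}

We fix positive integers, depending only on $X$, in the following order.
\begin{itemize}
\item $\delta$ is such that, in $X$ and in $\bar X$ for all sufficiently long fillings, triangles are $\delta$-slim and $(x\cdot z)_o\ge\min\{(x\cdot y)_o,(y\cdot z)_o\}-\delta$.
\item $\kappa\ge4\delta$ is such that loops of length at most $\kappa$ generate the mod $2$ homology of $X$, and also that of $X_0$ if $\Gamma$ is finitely presented.
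\item $\ell$ and $\mu$ come from the local-to-global principle with $a=4\kappa$.
\item $r=\kappa+\mu+7\delta$, \ $D=2r$, and $L=4r+2\ell+4\kappa$.
\end{itemize}
Call a filling \emph{deep} if it is as in Theorem~\ref{thm:filling} and $d(x,kx)>L$ for all $x\in X_L$ and $k\in K\setminus\{1\}$. Since $K$ is normal and $X_L$ is $\Gamma$-finite, there is a finite set $B\subset\Gamma\setminus\{1\}$ such that every filling whose kernels avoid $B$ is deep.

Take a deep filling with $\bar\Gamma$ hyperbolic, a quasiconvex subgroup $\bar H\le\bar\Gamma$, and a nonempty $\bar H$-finite set $\bar S\subset\bar X$. Let $\bar Z_0$ be the union of $J(\bar S)$ and the $D$-horoballs that meet it. Let $\bar Z$ be the $\kappa$-neighbourhood of $\bar Z_0$.

\begin{prop}\label{prop:lift}
Let $Z$ be a component of $\pi^{-1}(\bar Z)$, and let $H$ be its stabiliser in $\pi^{-1}(\bar H)$. Then:
\begin{enumerate}
\item $Z$ is $\mu$-quasiconvex;
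\item $H$ is relatively quasiconvex, and $Z\cap\pi^{-1}(\bar S)$ is $H$-finite; and
\item if $H\cap gPg^{-1}$ is infinite, then it contains $gN_Pg^{-1}$.
\end{enumerate}
\end{prop}
\begin{proof}
By slimness of quadrilaterals, $J(\bar S)$ is $2\delta$-quasiconvex. So is each $D$-horoball, since its vertical rays are geodesics that eventually become adjacent. Thus $\bar Z_0$ is $4\delta$-quasiconvex, and any $\bar x,\bar y\in\bar Z$ are joined in $\bar Z$ by a path of length at most $d(\bar x,\bar y)+4\kappa$. Note also that if $Z$ contains a vertex of depth at least $D+\kappa$, then it contains the whole $D$-horoball of that vertex.

Let $x,y\in Z$ with $d(x,y)\le\ell$. If $x$ has depth at least $D+\kappa+\ell$, then a geodesic $[x,y]$ lies in $Z$. Otherwise, lift a path in $\bar Z$ from $\pi(x)$ to $\pi(y)$ of length at most $d(x,y)+4\kappa$, starting at $x$. The lift lies in $Z$ and ends at $ky$ for some $k\in K$. As $y\in X_L$ and $d(y,ky)\le2\ell+4\kappa$, we have $k=1$. The local-to-global principle therefore applies to shortest paths in $Z$, which gives (1).

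An element of $\pi^{-1}(\bar H)$ that sends one vertex of $Z$ into $Z$ belongs to $H$. So $Z$ meets the preimage of any $\bar H$-finite set in an $H$-finite set. This applies to $\bar S$. It also applies to $\bar Z\cap\bar X_r$, which lies in the $\kappa$-neighbourhood of $J(\bar S)\cap\bar X_{r+\kappa}$ because $D>r+\kappa$. Now $H\subset X_0$ lies in a bounded neighbourhood of $Z$. By (1), each vertex of $J(H)\cap X_0$ is boundedly close to $H$ or within $\mu+2\delta\le r$ of $Z\cap X_r$. This gives (2).

If $H\cap gPg^{-1}$ is infinite, then geodesics between points of one of its orbits in $Z$ go arbitrarily deep into the horoball on $gP$. By (1), $Z$ contains the corresponding $D$-horoball. The group $gN_Pg^{-1}\le K$ permutes the components of $\pi^{-1}(\bar Z)$ and preserves this $D$-horoball. So it preserves $Z$, which gives (3).
\end{proof}

A \emph{wall} is a partition $w=\{U,X_0\setminus U\}$ into nonempty sets such that its stabiliser $H_w$ is relatively quasiconvex and $\dd U$ is $H_w$-finite. It is enough to check these conditions for a subgroup of $H_w$, as that subgroup then has finite index. For a $\Gamma$-finite set $\calW$ of walls, let $d_\calW(g,h)<\infty$ be the number of walls in $\calW$ separating $g$ from $h$.

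\begin{prop}\label{prop:walls}
Suppose some deep filling with every $\bar P$ finite is cubulable. Then there is a $\Gamma$-finite set $\calW$ of walls such that:
\begin{enumerate}
\item for $w\in\calW$ and $P\in\calP$, the group $H_w\cap P$ is finite or has finite index in $P$;
\item each $P\in\calP$ is $d_\calW$-bounded; and
\item each infinite $d_\calW$-bounded subgroup is conjugate into some $P\in\calP$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $m\ge r$ so that level $m$ of every horoball in $\bar X$ is a complete graph. Then $\bar X_m$ is convex in $\bar X$, and $\bar\Gamma$ acts on it properly and cocompactly.

Let $\sigma=[x,x']$ be a geodesic in $X$ of length $2r$ with midpoint $o\in X_0$. Since $L\ge4r$, its image $[\bar x,\bar x']$ is a geodesic with midpoint $\bar o$. Consider
\[A=\{y\in\bar X_m:(y\cdot\bar x)_{\bar o}\ge3\delta\},\qquad A'=\{y\in\bar X_m:(y\cdot\bar x')_{\bar o}\ge3\delta\}.\]
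As $(\bar x\cdot\bar x')_{\bar o}=0$, these sets are disjoint and the Gromov products between them are at most $2\delta$. Proposition~\ref{prop:cuts} gives a cut $\bar U\subset\bar X_m$, with group $\bar H$, that contains $A$ and misses $A'$. Enlarge $\bar U$ by adding the part of depth greater than $m$ of each horoball whose level $m$ lies entirely in $\bar U$.

Let $\bar S$ be the set of endpoints of the edges of $\dd\bar U$ in $\bar X$. It is $\bar H$-finite and lies in $\bar X_{m+1}$. Each $s\in\bar S$ is within distance $2$ of both $\bar X_m\cap\bar U$ and $\bar X_m\setminus\bar U$. Hence $(s\cdot\bar x)_{\bar o}$ and $(s\cdot\bar x')_{\bar o}$ are at most $5\delta$.

Form $\bar Z$ from $\bar S$. A vertex $z\in J(\bar S)$ is $\delta$-close to some $[\bar o,s]$ with $s\in\bar S$. So $(z\cdot\bar x)_{\bar o}\le6\delta$, and $d(z,\bar x)\ge r-6\delta$. The $D$-horoballs are at distance at least $D-r=r$ from $\bar x$. The same holds for $\bar x'$, and therefore
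\begin{equation}\label{eq:far}
d(\bar x,\bar Z)>\mu\quad\text{and}\quad d(\bar x',\bar Z)>\mu.
\end{equation}

Put $V=\pi^{-1}(\bar U)$. Since $\bar x\in A$ and $\bar x'\in A'$, an odd number of edges of $\sigma$ lie in $\dd V$. The subsegment they span projects into $J(\bar S)$, so it lies in a single component $Z$ of $\pi^{-1}(\bar Z)$. By Lemma~\ref{lem:restrict} and the choice of $\kappa$, the edges of $\dd V$ in $Z$ form $\dd U_\sigma$ for some $U_\sigma\subset X$. By \eqref{eq:far} and Proposition~\ref{prop:lift}(1), a geodesic containing $\sigma$ cannot meet $Z$ beyond $x$ or $x'$. Thus:
\begin{quote}
$(*)$ Every geodesic containing $\sigma$ crosses $\dd U_\sigma$ an odd number of times, and only within $\sigma$.
\end{quote}

There are finitely many orbits of segments $\sigma$. Construct $U_\sigma$ for one segment in each orbit. Let $\calW$ consist of the nontrivial partitions of $X_0$ induced by the translates of these sets. By Proposition~\ref{prop:lift}, they are walls and satisfy (1).

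Two elements of $P$ are joined by a path that descends vertically to depth $m+2$, travels at that depth, and returns vertically. Only its $2m+4$ vertical edges can lie in a translate of some $\dd U_\sigma$, and each lies in boundedly many. This proves (2).

On a geodesic from $1$ to $g\in\Gamma$, choose successive vertices $o_1,\dots,o_n\in X_0$ at distance more than $r$ from one another and from the endpoints. We can make $n$ tend to infinity with the word length of $g$ relative to $\calP$. By $(*)$, some wall $w_i\in\calW$ separates $1,o_1,\dots,o_{i-1}$ from $o_{i+1},\dots,o_n,g$. The walls with odd index are distinct, so $d_\calW(1,g)\ge n/2$. Hence a $d_\calW$-bounded subgroup has no loxodromic element, and so it is finite or parabolic. This proves (3).
\end{proof}

Sageev's construction \cite{Sageev,CN} turns a $\Gamma$-finite set $\calW$ of walls into an action on a CAT(0) cube complex $C(\calW)$. Its hyperplanes correspond to the walls, and two cross exactly when all four intersections of their sides are nonempty. A subgroup has bounded orbits exactly when it is $d_\calW$-bounded.

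We prove cocompactness in a form that also serves in the next section. The argument is of the kind used in \cite{HruskaWise,EG}. Call a group $P$ \emph{diagonal} if it has a finite index free abelian subgroup with a basis $a_1,\dots,a_n$ such that each $\langle a_i\rangle$ is normal in $P$. We then fix such a basis and put $L_j=\langle a_i:i\ne j\rangle$.

\begin{lem}\label{lem:cocompact}
Let $\calW$ be a $\Gamma$-finite set of walls. Suppose that whenever $H_w\cap P$ is infinite and of infinite index in $P\in\calP$, the group $P$ is diagonal and $H_w\cap P$ is commensurable with some $L_j$. Then $\Gamma$ acts cocompactly on $C(\calW)$.
\end{lem}
\begin{proof}
Each $H_w$ is finitely generated. So we may equivariantly choose connected $H_w$-finite sets $Y_w\subset X_0$ containing the edges cut by $w$. Crossing walls $w,w'$ have $Y_w\cap Y_{w'}\ne\emptyset$. Otherwise each of these sets lies on one side of the other wall, and the intersection of the two remaining sides has no outgoing edge, so it is empty.

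The sets $J_w=J(Y_w)$ are $2\delta$-quasiconvex. By relative quasiconvexity, each vertex of $X$ lies in only finitely many of them. We will show that, for any finite family of pairwise crossing walls, all the $J_w$ meet a ball of uniformly bounded radius centred in $X_0$. Such families then have bounded size and form finitely many orbits. As maximal cubes correspond to maximal families, the lemma follows.

Finitely many pairwise intersecting $2\delta$-quasiconvex sets all come within a distance $\nu=\nu(\delta)$ of one vertex $p$. This is the coarse Helly property \cite{CDV}: take for $p$ the projection of a base point to the set farthest from it. We are done unless $p$ is very deep in a horoball, which we may assume is the horoball on some $P\in\calP$.

Let $\Sigma$ be the part of this horoball at depth at most $5\delta$. The walls with $J_w\cap\Sigma\ne\emptyset$ form finitely many $P$-orbits, and for each of them $J_w\cap\Sigma$ is $(H_w\cap P)$-finite. If $H_w\cap P$ is finite, then $J_w\cap\Sigma$ has uniformly bounded diameter, so $J_w$ enters the horoball only to bounded depth. We may therefore assume that $H_w\cap P$ is infinite for every wall in our family.

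Let $w,w'$ be two of these walls, and let $y\in Y_w\cap Y_{w'}$. Taking a limit of geodesics $[y,hy]$ with $h\in H_w\cap P$, we find in $J_w$ a ray from $y$ to the parabolic point of $P$. There is such a ray in $J_{w'}$ too, and the two rays stay $2\delta$-close. Looking at depth $2\delta+1$, we see that $J_w\cap\Sigma$ and $J_{w'}\cap\Sigma$ come within $2\delta$ of each other.

Each $J_w\cap\Sigma$ is at uniformly bounded Hausdorff distance from $P$ or from a coset of some $L_j$. In $\Z^n$, translates of coordinate hyperplanes that pairwise come close all pass near a common point. So all the $J_w$ pass uniformly near one element of $P$.
\end{proof}

We can now lift cubulations.

\begin{thm}\label{thm:lift}
If some filling of $(\Gamma,\calP)$ whose kernels avoid $B$ is hyperbolic and cubulable, then $(\Gamma,\calP)$ is relatively cubulable.
\end{thm}
\begin{proof}
The filling $\bar\Gamma$ is residually finite and hyperbolic relative to the groups $\bar P$. By Theorem~\ref{thm:msqt}, we can fill it again, along finite index subgroups that miss the images of the sets $B\cap P$, and keep it cubulable. The composite is a deep filling of $\Gamma$ with finite peripheral images. Let $\calW$ be given by Proposition~\ref{prop:walls}. The action on $C(\calW)$ is cocompact by Lemma~\ref{lem:cocompact}. Each $P$ has bounded orbits, so it is elliptic, and a finite index subgroup $P'$ fixes a vertex $v_P$.

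Let $T$ be an infinite cube stabiliser. After conjugating, $T\le P$ for some $P\in\calP$. Let $v$ be a vertex of the cube. A finite index subgroup of $T$ fixes $v$ and $v_P$ and preserves each of the finitely many walls $w$ between them. For these walls $H_w\cap P$ is infinite, hence of finite index in $P$. The intersection of $P'$ with these groups $H_w$ fixes $v$. Applying this to every vertex of the cube shows that $T$ has finite index in $P$.
\end{proof}

Combining this with Theorem~\ref{thm:gm} gives a converse to Theorem~\ref{thm:msqt}.

\begin{cor}\label{cor:converse}
Let $\calP$ be a finite almost malnormal family of quasiconvex cubulable subgroups of a hyperbolic group $\Gamma$. If some filling whose kernels avoid $B$ is hyperbolic and cubulable, then $\Gamma$ is cubulable. \qed
\end{cor}

\section{Cutting the cusps}

A proper action needs walls that cut the peripheral subgroups. We lift these from fillings in which one cusp survives as a line.

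\begin{thm}\label{thm:abelian}
If $(\Gamma,\calP)$ is relatively cubulable and every $P\in\calP$ is diagonal, then $\Gamma$ is cubulable.
\end{thm}
\begin{proof}
The group $\Gamma$ is finitely presented, since its peripheral subgroups are. By Theorem~\ref{thm:descend} and the remark after it, some deep filling with finite peripheral images is cubulable. Let $\calW_0$ be the set of walls from Proposition~\ref{prop:walls}.

Fix $P\in\calP$ and an index $j$. Fill $P$ along $N_P=\langle a_i^k:i\ne j\rangle$. Fill each other peripheral subgroup along the group generated by the $k$th powers of its whole basis. For $k$ sufficiently divisible, this filling is deep, and $\bar\Gamma$ is hyperbolic and cubulable by the same remark.

The group $\bar P$ is two-ended. Partition it into infinite sets $A,A'$ joined by only finitely many edges of its Cayley graph. They accumulate on distinct points of $\partial\bar\Gamma$. So Proposition~\ref{prop:cuts} gives a cut $\bar U\subset\bar X_0$, with group $\bar H$, such that $\bar U\cap\bar P=A$. From each endpoint of the finitely many edges just mentioned, draw the vertical segment of length $D$ in the horoball on $\bar P$. Let $\bar S$ consist of the $\bar H$-translates of these segments and the endpoints of all edges of $\dd\bar U$ in $\bar X_0$.

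Form $\bar Z$ from $\bar S$. It contains the $D$-horoball on $\bar P$. Let $Z$ be the component of $\pi^{-1}(\bar Z)$ containing the $D$-horoball on $P$. Apply Lemma~\ref{lem:restrict} in $X_0$ to $V=\pi^{-1}(\bar U)$ and $Z\cap X_0$, obtaining $U\subset X_0$. Thanks to the vertical segments, every edge of $\dd V$ in the Cayley graph of $P$ lies in $Z$. So we may assume that $U\cap P=V\cap P$. By Proposition~\ref{prop:lift}(2), $U$ defines a wall $w_{P,j}$. By Proposition~\ref{prop:lift}(3), the translates of this wall satisfy the hypothesis of Lemma~\ref{lem:cocompact}: a subgroup of $P$ containing $N_P$ is commensurable with $L_j$ or with $P$.

Suppose $a\in\langle a_1,\dots,a_n\rangle$ has nonzero $j$th coordinate. Then $\{i:a^i\in U\}$ differs from a half-line of $\Z$ by a finite set. The walls $a^iw_{P,j}$ are therefore distinct, and the number of them separating $1$ from $a^q$ tends to infinity with $q$.

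Let $\calW$ be the union of $\calW_0$ and the orbits of all the walls $w_{P,j}$. The action on $C(\calW)$ is cocompact by Lemma~\ref{lem:cocompact}. An infinite cell stabiliser would be $d_\calW$-bounded, hence conjugate into some $P$ by Proposition~\ref{prop:walls}(3). The previous paragraph rules this out. A cocompact action with finite cell stabilisers is proper.
\end{proof}

\section{Back to mapping tori}

Let $G$ be hyperbolic relative to $\calA$, and let $\phi$ be an automorphism permuting the conjugacy classes in $\calA$. The \emph{suspension} of $A\in\calA$ is its normaliser $A\rtimes\Z$ in $G\rtimes_\phi\Z$. We take one suspension for each $\phi$-orbit.

\begin{thm}\label{thm:relative}
Suppose every $A\in\calA$ is residually finite. If $\Gamma=G\rtimes_\phi\Z$ is hyperbolic relative to the suspensions, then it is relatively cubulable.
\end{thm}
\begin{proof}
Let $N_A$ be the intersection of the subgroups of index at most $k$ in $A$. As $A$ is finitely generated, $N_A$ has finite index. These subgroups are characteristic, and $\phi$ permutes their conjugacy classes. So they define a filling $\bar G$ of $G$ and a filling $\bar\Gamma=\bar G\rtimes\Z$ of $\Gamma$. By residual finiteness, both are as long as we wish for large $k$. The peripheral quotients are finite for $\bar G$ and two-ended for $\bar\Gamma$, so both groups are hyperbolic. Then $\bar\Gamma$ is cubulable by Theorem~\ref{thm:dkm}, and Theorem~\ref{thm:lift} applies.
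\end{proof}

For any automorphism of a torsion-free hyperbolic group, the maximal polynomially growing subgroups form, up to conjugacy, a finite invariant malnormal quasiconvex family. The mapping torus is hyperbolic relative to their suspensions \cite{DKrel}. Hence:

\begin{cor}\label{cor:poly}
Let $\phi$ be any automorphism of a torsion-free residually finite hyperbolic group $G$. Then $G\rtimes_\phi\Z$ is cubulable relative to the suspensions of the maximal polynomially growing subgroups. \qed
\end{cor}

The next corollary needs no assumption on torsion or finite quotients.

\begin{cor}\label{cor:main}
If $G$ is hyperbolic and $\Gamma=G\rtimes\Z$ is hyperbolic relative to virtually abelian subgroups, then $\Gamma$ is cubulable.
\end{cor}
\begin{proof}
We may discard the virtually cyclic peripheral subgroups. Let $P$ be a remaining one. As $G$ contains no $\Z^2$, the group $P$ is virtually $\Z^2$, the subgroup $P\cap G$ is two-ended, and $GP$ has finite index in $\Gamma$. So the $\Gamma$-conjugates of the groups $P\cap G$ form finitely many $G$-conjugacy classes. They are quasiconvex in $G$ because they are two-ended, and they form an almost malnormal family because the peripheral subgroups of $\Gamma$ do. Thus $G$ is hyperbolic relative to them, and their suspensions are the groups $P$. By Theorem~\ref{thm:relative}, $\Gamma$ is relatively cubulable.

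Each $P$ acts through a finite group on a normal finite index subgroup $\Z^2$, preserving the line spanned by $\Z^2\cap G$. By Maschke's theorem, it preserves a complementary rational line. So $P$ is diagonal, and Theorem~\ref{thm:abelian} applies.
\end{proof}

\section{Giving up surjectivity}\label{sec:ascending}

In this section $\phi$ is an injective endomorphism of a hyperbolic group $G$, and
\[\Gamma=\langle G,t\mid t^{-1}gt=\phi(g)\text{ for }g\in G\rangle\]
is hyperbolic. The \emph{height} of an element is its exponent sum in $t$. Replacing $\phi$ by a power, or $G$ by a $\phi$-invariant finite index subgroup, replaces $\Gamma$ by a finite index subgroup. We do so freely.

\begin{lem}
Some $\phi$-invariant finite index subgroup of $G$ is a free product of closed hyperbolic surface groups and a free group.
\end{lem}
\begin{proof}
There are finitely many conjugacy classes of maximal one-ended subgroups of $G$, and $\phi$ sends each such subgroup into one. Suppose a power of $\phi$ sends $S$ into a conjugate of itself. Then it maps onto that conjugate, as one-ended hyperbolic groups are co-Hopfian \cite{Sela,Moioli}. So $\Gamma$ contains a group $S\rtimes\Z$, which has no $\Z^2$-subgroup. This forces $S$ to be virtually a closed surface group \cite[Prop.~5.1]{DKM}. Every other maximal one-ended subgroup embeds in such an $S$, necessarily with finite index.

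Thus $G$ is a finite graph of finite and virtual surface groups with finite edge groups, and so it is virtually torsion-free. The intersection of all subgroups of index at most $n$ is $\phi$-invariant, and has the required form for large $n$.
\end{proof}

Assume from now on that $G$ is such a free product. Its finitely generated subgroups are then quasiconvex and separable.

A \emph{free factor system} is the set of conjugacy classes of the nontrivial factors $A_i$ in a decomposition $G=A_1*\dots*A_k*G'$. It \emph{carries} the subgroups that are conjugate into some $A_i$, and this orders the systems. By the theorems of Kurosh and Grushko, chains of systems have bounded length, each family of subgroups is carried by a smallest system, and the nontrivial $\phi$-preimages of the conjugates of the factors of $\calA$ form a system $\phi^{-1}\calA$.

Call a nontrivial finitely generated subgroup $T\le G$ \emph{periodic} if $\phi^n(T)$ is conjugate to $T$ for some $n\ge1$. For free groups, the system in the next lemma is Mutanguha's maximal fixed free factor system \cite{Mutanguha}.

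\begin{lem}\label{lem:fixed}
After replacing $\phi$ by a power, there is a free factor system $\calA=(A_1,\dots,A_k)$ that carries every periodic subgroup and has $\phi(A_i)$ conjugate to $A_i$ for all $i$.
\end{lem}
\begin{proof}
Choose a finite family $\calF$ of periodic subgroups for which the smallest system $\calA$ carrying it is maximal. Then $\calA$ carries every periodic subgroup. Pass to a power of $\phi$ that fixes each conjugacy class in $\calF$. Then $\phi^{-1}\calA$ carries $\calF$, so it carries the factors of $\calA$.

Let $A$ be one of these factors, and let $T_1,\dots,T_p\le A$ represent the members of $\calF$ that it carries. The only free factor system of $A$ carrying all the $T_q$ is $(A)$ itself. The group $\phi(A)$ is carried by $\calA$ and contains a conjugate of $T_1$. So composing $\phi$ with an inner automorphism gives an injection $\psi\colon A\to A$. By malnormality, $\psi(T_q)$ is conjugate to $T_q$ in $A$. We must show that $\psi$ is onto.

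Write $A=\pi_1M$, where $M$ is a wedge of circles and surfaces. Give each surface one vertex and one $2$-cell, which has at least six sides. Let $M_n$ be the cover corresponding to $\psi^n(A)$. Represent each $T_q$ by a finite connected graph mapping to $M$, and lift it to $M_n$ so as to represent $\psi^n(T_q)$. The union $Y_n'$ of the images has at most $c$ cells, with $c$ independent of $n$. For each lifted surface $\Sigma\subset M_n$ that meets $Y_n'$, add the relatively compact components of $\Sigma\setminus Y_n'$. Call the resulting finite complex $Y_n$.

The other components of $\Sigma\setminus Y_n'$ have noncompact closure, so they deformation retract into the $1$-skeleton, fixing $Y_n'$ and all vertices. Thus, up to homotopy, $M_n$ is obtained from $Y_n$ by attaching graphs and surfaces along vertices. The components of $Y_n$ therefore define a free factor system of $\psi^n(A)$ carrying all the $\psi^n(T_q)$. It follows that $Y_n$ is connected and $\pi_1Y_n=\psi^n(A)$.

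Suppose we added $v$ vertices, $e$ edges and $f$ faces. Then $6v\le2e$ and $6f\le2(e+c)$, so
\[1-b_1(A)\le\chi(Y_n)\le c+v-e+f\le(4c-e)/3.\]
Hence $Y_n$ has boundedly many cells, and the groups $\psi^n(A)$ fall into finitely many conjugacy classes. A separable subgroup is not conjugate to a proper subgroup of itself. So $\psi^m(A)=\psi^n(A)$ for some $m>n$, and $\psi$ is onto.
\end{proof}

Choose $t_i\in tG$ normalising $A_i$, and put $P_i=A_i\rtimes\langle t_i\rangle\le\Gamma$.

\begin{lem}\label{lem:malnormal}
The groups $P_i$ form a malnormal family of quasiconvex subgroups.
\end{lem}
\begin{proof}
Suppose $1\ne x\in P_i\cap\gamma P_j\gamma^{-1}$. Changing $\gamma$ within $P_i\gamma P_j$, we may assume that it has height zero. Replacing it by $t_i^{-n}\gamma t_j^n$ for large $n$, we may assume that $\gamma\in G$. If $x$ has height zero, then $x\in A_i\cap\gamma A_j\gamma^{-1}$. Otherwise, up to inversion, $x\in t^nG$ for some $n>0$. Since $x$ normalises $\langle A_i,\gamma A_j\gamma^{-1}\rangle$, this group is periodic, and so it is carried by $\calA$. In both cases, malnormality of $\calA$ gives $i=j$ and $\gamma\in A_i$.

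For quasiconvexity we build a coarsely Lipschitz retraction onto $P_i$, in the manner of \cite{Mitra,DKM}. Write $A=A_i$ and take $t_i$ as the stable letter $t$, so that $\phi(A)=A$. The increasing chain $\phi^{-n}\calA$ is constant from some $n_0$ on. With $m=n_0+1$, we claim that
\begin{equation}\label{eq:trivial}
A\cap g\phi^m(G)g^{-1}=1\quad\text{for all }g\in G\setminus\phi(G).
\end{equation}
Indeed, suppose $x\ne1$ and $g\phi^m(x)g^{-1}\in A$. Then $\phi^{n_0}(x)\in hA_jh^{-1}$ for some $h\in G$ and some $j$. Malnormality gives $j=i$ and $g\phi(h)\in A=\phi(A)$, so $g\in\phi(G)$.

Let $p\colon G\to A$ be a closest point projection. It is coarsely Lipschitz. Since $\phi$ is a quasi-isometric embedding with $\phi(A)=A$, the maps $p\phi$ and $\phi p$ are at bounded distance. By \eqref{eq:trivial} and quasiconvexity, the sets $p(g\phi^m(G))$ with $g\notin\phi(G)$ have uniformly bounded diameter.

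Write $\gamma\in\Gamma$ as $t^agt^{-b}$ with $a\in\Z$, $g\in G$ and $b\ge0$ minimal. Note that $g\notin\phi(G)$ if $b>0$. Set $\rho(\gamma)=t^ap(g)$; this is the identity on $P_i$. Multiplying $\gamma$ on the right by $t$ leaves $\rho(\gamma)$ unchanged if $b>0$. If $b=0$, it gives $t^{a+1}p(\phi(g))$, which is close to $\rho(\gamma)t$. Multiplying by a generator $s$ of $G$ replaces $g$ by $g\phi^b(s)$. This moves $g$ a bounded amount if $b<m$, and keeps it in $g\phi^m(G)$ if $b\ge m$. So $\rho$ is coarsely Lipschitz, and $P_i$ is undistorted.
\end{proof}

\begin{thm}\label{thm:ascending}
If $G$ and its ascending HNN extension $\Gamma$ are hyperbolic, then $\Gamma$ is cubulable.
\end{thm}
\begin{proof}
Each surface factor of $G$ is eventually mapped into a periodic one. After taking a further power, $\phi$ maps every surface factor into a conjugate of some $A_i$. The groups $P_i$ are hyperbolic by Lemma~\ref{lem:malnormal}, hence cubulable by Theorem~\ref{thm:dkm}.

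Fill $(\Gamma,\{P_i\})$ along characteristic finite index subgroups $N_i\le A_i$ that avoid $B$. The quotient $\bar\Gamma$ is hyperbolic, as each $P_i/N_i$ is two-ended. It is the mapping torus $(\varinjlim\bar G)\rtimes\Z$ of the induced, possibly non-injective, endomorphism of
\[\bar G=(A_1/N_1)*\dots*(A_k/N_k)*G'.\]
This endomorphism has finite image on each surface factor of $G'$. Replacing those factors by their finite images does not change the direct limit. So $\bar\Gamma$ is the mapping torus of an endomorphism $\theta$ of a finitely generated virtually free group.

Let $F$ be a $\theta$-invariant free subgroup of finite index. As in \cite{Kapovich}, the ranks of the groups $\theta^n(F)$ stabilise, so $\theta$ is injective on $\theta^n(F)$ for large $n$. The corresponding ascending HNN extension is $(\varinjlim F)\rtimes\Z$, which has finite index in $\bar\Gamma$. Hence $\bar\Gamma$ is cubulable by Theorem~\ref{thm:oai}, and $\Gamma$ is cubulable by Corollary~\ref{cor:converse}.
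\end{proof}

\end{document}
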